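\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ba}{\mathbf a}
\newcommand{\tH}{\tilde H}
\newcommand{\ph}{\mathrm{ph}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\pru}{\noindent{\bf Proof~~}}
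\newcommand{\epr}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf Asymptotic Completeness at Arbitrary Coupling\\[1ex]
for a Relativistic Particle in the Quantized Maxwell Field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the quantized Maxwell--Lorentz system: an extended particle with relativistic kinetic energy, minimally coupled to photons. Its charge density is localized and has total charge zero, and is otherwise arbitrary. We prove asymptotic completeness on the whole Hilbert space. Every state splits, for large times, into a freely moving dressed particle and free photons, and the scattering matrix is unitary. There is no infrared cutoff and no restriction on the coupling strength or the energy. We assume neither a Wiener condition nor a bound on the number of photons. The proof combines the compactness of the photon cloud with a kinematic fact: radiation carries a timelike or lightlike four-momentum, whereas the mass shells are spacelike.
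\end{abstract}

\section{Introduction}

An accelerated particle loses energy to the field it generates. One therefore expects every motion to end with a dressed particle of constant velocity, together with free radiation. For the classical Maxwell--Lorentz equations with an extended charge, attraction to the travelling waves (solitons) in local norms was proved in \cite{IKM}. Imaykin, Komech and Spohn \cite{IKS} also identified the radiation: a solution which starts near a soliton is asymptotic, in the global energy norm, to a soliton plus a free wave. They require the Wiener condition $\hat\rho(k)\ne0$, $k\neq0$, on the charge density $\rho$, and the vanishing of its moments up to order four.

In quantum theory the corresponding statement is called asymptotic completeness of Compton scattering; see \cite{Sp} for the background. We prove it for the quantization of the Hamiltonian of \cite{IKS}, for all states and for any strength of the coupling.

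In units where $\hbar$, the speed of light and the mass equal one, this Hamiltonian is
\begin{equation}\label{H}
H=\big[1+(p-A(q))^2\big]^{1/2}+H_f\qquad\mbox{on}\qquad \cH=L^2(\R^3)\otimes\cF .
\end{equation}
Here $q$ and $p$ are the position and momentum of the particle, $\cF$ is the photon Fock space, and $A$ is the transverse vector potential averaged with $\rho$. The field has energy $H_f$ and momentum $P_f$. The total momentum $P=p+P_f$ is conserved, so $H$ is a direct integral of operators $H(P)$. The place of the solitary manifold is taken by the union of the mass shells and by the space of dressed one-particle states,
\begin{equation}\label{S}
\cS=\{(\lambda,P):\ \lambda\mbox{ is an eigenvalue of }H(P)\},\qquad \cH_1=1_{\cS}(H,P)\cH .
\end{equation}
Let $W(h)$ be the Weyl operator which adds a wave $h$ to the field. We show that for every $\psi\in\cH$ and $\ve>0$ there are finitely many $\phi_j\in\cH_1$ and $h_j$ such that
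\begin{equation}\label{as}
\limsup_{t\to+\infty}\Big\|e^{-itH}\psi-\sum_j W(e^{-it|k|}h_j)\,e^{-itH}\phi_j\Big\|\le\ve ,
\end{equation}
and likewise for $t\to-\infty$. Moreover, the velocity $q(t)/t$ has a limit, which is the group velocity of the mass shell.

We assume only that $\rho$ is real and that
\begin{equation}\label{rho}
(1+|x|)^n\rho\in L^2(\R^3)\ \mbox{ for all } n,\qquad \int\rho(x)\,dx=0 .
\end{equation}
Thus the particle is neutral, as in \cite{IKS}. We do not treat nonzero total charge. In that case (\ref{as}) is not expected to hold: in related models a moving charge has no one-particle states \cite{Fr,HH} and is accompanied by infinitely many photons \cite{Pi,CFP}. We also obtain no rate of convergence, and we do not decide whether $\cS$ contains excited shells.

The closest earlier result is that of Fr\"ohlich, Griesemer and Schlein \cite{FGS}. They proved asymptotic completeness for a free particle coupled to massless scalar bosons under three restrictions: the interaction is switched off for all sufficiently soft bosons, the coupling is small, and the energy lies below a threshold. Moving atoms are treated in \cite{FGS2}, again with an infrared cutoff. For the translation invariant massive Nelson model, completeness is known below the two-boson threshold \cite{DM}. For confined systems it holds for massive bosons \cite{DG}, for nearly harmonic potentials in the dipole approximation \cite{Sp97}, and for the weakly coupled massless spin-boson model \cite{DGK,FS}. For more general massless models, see the partial results of \cite{Ge} and the theorem of \cite{FS}, which assumes a bound on the photon number uniform in time. The bottom of the spectrum of operators of type (\ref{H}) is studied in \cite{MS,KM}. Our proof removes all three restrictions of \cite{FGS} for the relativistic kinetic energy; see also Remark~\ref{other}.

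The main difficulty is that finite energy does not bound the number of emitted photons. Each photon causes a recoil. An infinite cascade could therefore steer the momentum of the particle into a set of measure zero, on which $H(P)$ has embedded or degenerate eigenvalues. At large coupling we have no control of these eigenvalues. We exclude such a cascade in three steps.

I. At most times the photons either belong to a cloud around the particle or are far away and outgoing. When the outgoing photons are removed, the cloud has a substantial component in a fixed finite dimensional space (Proposition~\ref{cloud}).

II. In each cell of a partition of space, this geometric removal agrees with a removal of {\it asymptotic} photons (Proposition~\ref{compare}). The latter preserves the final energy-momentum of the particle exactly. This allows us to work on sets of measure zero.

III. Near any point of $\R^4$, the spectral measure of a fixed cloud state is concentrated in spacelike directions, because the particle is slower than light (Lemma~\ref{cone}). But if radiation is still to come, the present energy-momentum differs from the final one by a nonzero vector of the forward light cone. These two facts are incompatible (Proposition~\ref{nocascade}).

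Several tools are borrowed. The radial photon coordinate comes from \cite{LP}, and was used for quantum fields in \cite{HS,JP}. The splitting into incoming and outgoing parts follows Enss \cite{En}, and the transfer of distant photons to a second Fock space follows \cite{DG}. The asymptotic fields are constructed as in \cite{HK,FGS}, and the splitting of the energy-momentum is an idea of \cite{FMS}. The projection in step I plays the role of a detector in the sense of \cite{AH}.

Section 2 states the result. Sections 3 and 4 contain the field equation and the propagation estimates, and Section 5 constructs the asymptotic fields. In Section 6 we formulate steps I and II, and Section 7 proves the spectral estimate for step III. The main theorem is deduced in Section 8. Steps II and I are proved in Sections 9 and 10. The appendices deal with the square root in (\ref{H}) and with the speed of propagation.

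\section{Main Results}

\subsection{Existence of Dynamics}

Let $\fh=\{h\in L^2(\R^3;\mathbb C^3):k\cdot h(k)=0\}$, and let $\cF$ be the symmetric Fock space over $\fh$, with vacuum $\Omega$. Set
$$
N=d\Gamma(1),\qquad H_f=d\Gamma(|k|),\qquad P_f=d\Gamma(k),\qquad W(h)=e^{a^*(h)-a(h)} .
$$
Write $k=r\om$ with $r=|k|$, and $\hat\rho(k)=(2\pi)^{-3/2}\int e^{-ik\cdot x}\rho(x)dx$. Then
$$
A_j(q)=a(e^{-ik\cdot q}g_j)+a^*(e^{-ik\cdot q}g_j),\qquad g_j(k)=\frac{\hat\rho(k)}{\sqrt{2r}}\,(e_j-\om_j\om).
$$
The operators $D_j=p_j-A_j(q)$ are symmetric on $\Dom(|p|)\cap\Dom(H_f)$. Define $T\ge1$ by requiring that $\|T\psi\|^2$ be the closure of the form $\|\psi\|^2+\sum_j\|D_j\psi\|^2$. The Hamiltonian $H$ is the form sum of $T$ and $H_f$. It is self-adjoint, and $H\ge T$, $H\ge H_f$.

The unitary map $e^{iq\cdot P_f}$, followed by the Fourier transform in $q$, identifies $\cH$ with $L^2(\R^3_P;\cF)$. We call this the {\it moving frame}. In this frame $q=i\nabla_P$, while $D$, $T$ and $H$ act as $D(P)=P-P_f-A(0)$, $T(P)$ and $H(P)=T(P)+H_f$.

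We denote spectral projections by $1(\cdots)$ and put $\langle a\rangle=1+|a|$. For $E>1$ let $\cH_E=1(H<E)\cH$. We also write
$$
X=(H,P),\qquad X_f=(H_f,P_f),\qquad \psi_\tau=e^{-i\tau H}\psi,\qquad h_\tau=e^{-i\tau r}h .
$$

\begin{pro}\label{fiber}
The operator $H(P)-H(0)$ is bounded and smooth in $P$ in the operator norm. Each derivative of positive order is bounded uniformly in $P$. If $|n|=1$ and $\vp$ is a unit vector in $1(H(P)\le E)\cF$, then
\begin{equation}\label{cE}
|\langle\vp,\,n\cdot\nabla H(P)\,\vp\rangle|\le c_E:=(1-E^{-2})^{1/2}<1 .
\end{equation}
\end{pro}
The proof is given in Appendix A. By the Duhamel formula, $\|\partial_P^\alpha e^{-i\tau H(P)}\|\le C_\alpha\langle\tau\rangle^{|\alpha|}$. Hence $\vt(H(P))$ has bounded derivatives of all orders for $\vt\in C_0^\infty(\R)$.

\subsection{The Main Result}

For $x=(\lambda,P)$ let $\Lambda_x$ be the projection onto $\ker(H(P)-\lambda)$.

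\begin{lemma}\label{shells}
The set $\cS$ is a countable disjoint union of bounded Borel sets $\cS_n$. Each $\cS_n$ lies in the graph of a function $\lambda_n:\R^3\to\R$ with Lipschitz constant less than one.
\end{lemma}
\pru The function $x\mapsto\|\Lambda_x\vp\|=\inf_j\|(1+ij(H(P)-\lambda))^{-1}\vp\|$ is upper semicontinuous. Fix $E$ and a small $\ve$. For a unit vector $\vp$ and a closed ball $B$ of radius $\ve$, the set
$\{x\in B:\lambda\le E,\ \|(1-\Lambda_x)\vp\|\le\ve\}$ is therefore compact. Countably many such sets cover $\cS\cap\{\lambda\le E\}$. If $x,x'$ lie in one of them, then
$$
(\lambda'-\lambda)\langle\Lambda_{x'}\vp,\Lambda_x\vp\rangle=\langle\Lambda_{x'}\vp,(H(P')-H(P))\Lambda_x\vp\rangle .
$$
By Proposition \ref{fiber}, $|\lambda'-\lambda|\le(c_E+C\ve)|P'-P|$. Extend the resulting Lipschitz functions to $\R^3$ and make the sets disjoint. \epr

The {\it group velocity} $V$ is the operator on $\cH_1$ which equals $\nabla\lambda_n(P)$ on $1_{\cS_n}(X)\cH$. Let $\fh_0=\{h\in\fh:r^{-1/2}h\in\fh\}$.

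\begin{theorem}\label{main}
Let (\ref{rho}) hold.

\noindent i) The strong limits $W_\pm(h)=\lim_{t\to\pm\infty}e^{itH}W(h_t)e^{-itH}$ exist for $h\in\fh_0$. The maps
$$
\cW_\pm:\ \phi\otimes W(h)\Omega\ \mapsto\ W_\pm(h)\phi
$$
extend to unitary operators from $\cH_1\otimes\cF$ onto $\cH$, and $X\cW_\pm=\cW_\pm(X\otimes1+1\otimes X_f)$. In particular, (\ref{as}) holds and the scattering matrix $\cW_+^*\cW_-$ is unitary.

\noindent ii) For every bounded continuous function $f$, in the strong sense,
$$
\lim_{t\to\pm\infty}e^{itH}f(q/t)e^{-itH}=\cW_\pm\,(f(V)\otimes1)\,\cW_\pm^* .
$$
iii) For almost every $P$ the operator $H(P)$ has no singular continuous spectrum, and the number of its eigenvalues below $E$, counted with multiplicity, is at most a constant $C(\rho,E)$.
\end{theorem}

We consider only $t\to+\infty$. The other case follows by time reversal, which is complex conjugation in $L^2(\R^3)$ combined with $h(k)\mapsto-\overline{h(-k)}$ in $\fh$.

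\section{The Field Equation}

The map $h\mapsto rh(r\om)$ identifies $\fh$ with $L^2(\R_+,dr;\mathfrak g)$, where $\mathfrak g$ is the space of square integrable tangent fields on the sphere. We regard $\fh$ as a subspace of $\hat\fh=L^2(\R,dr;\mathfrak g)$. On $\hat\fh\otimes\cH$ we define
$$
s=i\partial_r,\qquad z=s-\om\cdot q=e^{-ik\cdot q}\,s\,e^{ik\cdot q},\qquad \tH=H+r .
$$
The free evolution $e^{-i\tau r}$ increases $s$ by $\tau$. Thus $z$ is the position of a photon relative to the particle, measured along the direction of flight. It is positive for outgoing photons.

For $\psi\in\Dom(H^{1/2})$ let $\ba\psi$ be the function $k\mapsto a(k)\psi$. In the norm of $\fh\otimes\cH$,
\begin{equation}\label{aH}
\|\ba\psi\|=\|N^{1/2}\psi\|\le\infty,\qquad \|r^{1/2}\ba\psi\|\le\|H^{1/2}\psi\| .
\end{equation}
The annihilation operator of the moving frame is $e^{ik\cdot q}\ba$.

\begin{definition}
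A vertex is an operator $Z:\cH\to\fh\otimes\cH$ of the form
$$
(Z\psi)(r,\om)=e^{-ik\cdot q}\,r^{3/2}Z(P,r,\om)\psi,\qquad r\ge0,
$$
where the operators $Z(P,r,\om):\cF\to\mathbb C^3\otimes\cF$ have the following properties. For $r$ in any bounded set they are uniformly continuous in norm, and all their derivatives in $(P,r)$ are bounded. Moreover, $\int r^3\sup_P\|Z(P,r,\om)\|^2dr\,d\om<\infty$.
\end{definition}

\begin{lemma}\label{field}
There is a vertex $G$ with the following properties. Let $h\in\fh$ have compact support in $\R^3\setminus0$, and put $G_h=\langle h,G\,\cdot\,\rangle_\fh$, a bounded operator on $\cH$. Then, strongly,
\begin{align}
\frac d{d\tau}\,e^{i\tau H}W(h_\tau)e^{-i\tau H}&=ie^{i\tau H}W(h_\tau)B(h_\tau)e^{-i\tau H},\label{dW}\\
B(h)&=-\int_0^1W(uh)^*(G_h+G_h^*)W(uh)\,du .\label{B}
\end{align}
For $\psi\in\Dom(H^{1/2})$,
\begin{equation}\label{Duh}
\ba\psi_\tau=e^{-i\tau\tH}\ba\psi+i\int_0^\tau e^{-iu\tH}G\psi_{\tau-u}\,du .
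\end{equation}
\end{lemma}
The proof is given in Appendix A.

The operator $e^{-iu\tH}Ge^{-iu'H}$ is a vertex whose bounds grow polynomially in $u,u'$. Hence (\ref{Duh}) and the Fourier representation of $\vt\in C_0^\infty(\R)$ show that
\begin{equation}\label{Zt}
Z_\vt:=\ba\,\vt(H)-\vt(\tH)\,\ba\quad\mbox{is a vertex.}
\end{equation}
Given $E$, take $\vt=1$ on $[0,E]$ with support in $(-1,E+1)$, and take $\vt_1\in C_0^\infty(\R)$ equal to $1$ on $[0,E+1]$. Put $M=\vt_1(H)\vt_1(r)$. Then $(1-M)\vt(\tH)=0$ on $\fh\otimes\cH$, and so
\begin{equation}\label{M}
\ba\psi=M\ba\psi+Z_0\psi\quad\mbox{for }\psi\in\cH_E,\qquad\mbox{where } Z_0=(1-M)Z_\vt\mbox{ is a vertex.}
\end{equation}

We call an operator $Z:\cH\to\hat\fh\otimes\cH$ {\it photon-compact} if $e^{ik\cdot q}Z$ is a norm limit of finite sums $\psi\mapsto\sum h_i\otimes B_i\psi$, with $h_i\in\hat\fh$ and $B_i$ bounded.

\begin{lemma}\label{vertex}
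Let $Z$ be a vertex and $0<\ka\le1$.

\noindent i) $Z$ is photon-compact.

\noindent ii) For $f\in C_0^\infty(\R)$ and $d\ge0$,
$$
\|1(|z|\ge d)f(r/\ka)Z\|\le C\min(\ka,1/d)^2 .
$$
iii) Let $\chi$ be supported in $[\ka,r_0]$, with $r_0$ fixed and $|\chi^{(m)}|\le C_m\ka^{-m}$. Then for $\ka d\ge1$, $a>0$ and all $m$,
$$
\|1(|z|>d)\chi(r) Z\|+\|1(s>a+d)\chi(r) Z\,1(|q|<a)\|\le C_m\ka^{-1}(\ka d)^{-m}.
$$
\end{lemma}
\pru i) Discard large $r$. Then approximate $Z(P,r,\om)$, uniformly in $P$, by step functions of $(r,\om)$.

ii) Split $1(r>0)r^{3/2}f(r/\ka)Z(P,r,\om)$ into smooth dyadic pieces with $r\sim2^{-j}\le C\ka$. The Fourier transform in $r$ of such a piece has norm at most $C2^{-5j/2}\langle2^{-j}z\rangle^{-3}$. The sum over $j$ is at most $C\min(\ka,1/|z|)^{5/2}$. Integrate its square over $|z|\ge d$.

iii) For the first term, integrate by parts in $r$ in the same Fourier transform. For the second, write $e^{-ik\cdot q}Z(P,r,\om)=Z(P+k,r,\om)e^{-ik\cdot q}$ and integrate by parts against $e^{ir(s-\om\cdot q)}$, which now stands next to $1(|q|<a)$. Each step gains a factor $(\ka(s-a))^{-1}$. \epr

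\section{Propagation Estimates}

We shall use the following standard fact. If $Y$ is self-adjoint, $B$ is bounded, and $B(u)=e^{iuY}Be^{-iuY}$, then
\begin{equation}\label{pl}
\|1(Y\ge a+d)\,B\,1(Y\le a)\|\le C_m\,d^{-m}\sup_u\|B^{(m)}(u)\| .
\end{equation}
To see this, replace $B$ by $d\int f(du)B(u)\,du$, where the Fourier transform of $f$ equals $1$ near zero and is smooth with support in $(-1,1)$. The left side then vanishes, and Taylor's formula bounds the error.

The next lemma is a maximal velocity bound of a familiar type, cf.\ \cite{HSS}. It is proved in Appendix B.

\begin{lemma}\label{speed}
For every $\vt\in C_0^\infty(\R)$ there is $c<1$ such that, for $|n|=1$, $a\in\R$, $d\ge c|\tau|$ and all $m$,
$$
\|1(n\cdot q>a+d)\,e^{-i\tau H}\vt(H)\,1(n\cdot q<a)\|\le C_m\langle d\rangle^{-m}.
$$
\end{lemma}

\begin{cor}
For every $\vt\in C_0^\infty(\R)$ there is $\beta\in(0,1)$ such that, for $\tau,d\ge0$ and $a\in\R$,
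\begin{align}
\|1(|q|>2d+(1-\beta)\tau)\,e^{-i\tau H}\vt(H)\,1(|q|<d)\|&\le C_m\langle d+\tau\rangle^{-m},\label{ball}\\
\|1(\pm z>a+d)\,e^{\pm i\tau\tH}\vt(H)\,1(\pm z<a+\beta\tau)\|&\le C_m\langle d+\tau\rangle^{-m}.\label{zprop}
\end{align}
For $d\ge1$ and $\Psi\in\hat\fh\otimes\cH$,
\begin{equation}\label{Kato}
\int_\R\|1(|z|<d)\,e^{-i\tau\tH}\vt(H)\Psi\|^2d\tau\le Cd\,\|\Psi\|^2 .
\end{equation}
\end{cor}
\pru For (\ref{ball}), cover the exterior of a ball of radius $a$ by finitely many half-spaces $n\cdot q>(1-\ve)a$. For (\ref{zprop}), recall that $e^{\pm i\tau r}$ translates $s$, and apply Lemma \ref{speed} at fixed $(s,\om)$ with $n=\mp\om$. The two half-spaces are at distance $d+(1-\beta)\tau$.

Finally, the operator $1(|z|<d)e^{-i\tau\tH}|\vt|^2(H)1(|z|<d)$ is uniformly bounded. By (\ref{zprop}) its norm is $O(\tau^{-2})$ for $|\tau|\ge Cd$. The integral of this norm is thus at most $Cd$. Now (\ref{Kato}) follows by composing the map in question with its adjoint and using Young's inequality. \epr

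\section{Asymptotic Fields}

\begin{lemma}\label{Wplus}
The limits $W_+(h)$, $h\in\fh_0$, exist and form a regular representation of the Weyl relations. Moreover,
$$
e^{i\tau H-iy\cdot P}\,W_+(h)\,e^{-i\tau H+iy\cdot P}=W_+(e^{i\tau r-iy\cdot k}h).
$$
\end{lemma}
\pru Let $h$ be smooth with compact support in $\R^3\setminus0$. Let $\psi=\vt(H)\phi$, with $\phi$ compactly supported in $q$. By (\ref{ball}), $\|1(|q|\ge c\tau)\psi_\tau\|=O(\tau^{-\infty})$ for some $c<1$. Also $\|1(s<\frac{1+c}2\tau)h_\tau\|=O(\tau^{-\infty})$. Lemma \ref{vertex} iii) therefore gives
$$
\|G_{h_\tau}1(|q|<c\tau)\|+\|1(|q|<c\tau)G_{h_\tau}\|=O(\tau^{-\infty}).
$$
Weyl operators commute with $q$, so $\|B(h_\tau)\psi_\tau\|=O(\tau^{-\infty})$ by (\ref{B}). Hence the limit exists on $\psi$ by (\ref{dW}). The general case and the regularity follow by density from the bound
$$
\|(W(h_\tau)-1)H^{-1/2}\|\le C\|(1+r^{-1/2})h\| .
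$$
The algebraic relations pass to the limit. \epr

Let $a_+(h)$ be the annihilation operators of this representation. For $\psi\in\Dom(H^{1/2})$ the field operators at time $\tau$, applied to $\psi$, stay bounded. So $e^{i\tau H}a(h_\tau)\psi_\tau$ converges weakly to $a_+(h)\psi$. By (\ref{aH}), $r^{1/2}e^{i\tau\tH}\ba\psi_\tau$ has a weak limit, which we denote by $r^{1/2}\ba_+\psi$. It satisfies
\begin{equation}\label{aplus}
\|r^{1/2}\ba_+\psi\|\le\|H^{1/2}\psi\|,\qquad \ba_+\psi_\tau=e^{-i\tau\tH}\ba_+\psi .
\end{equation}
For bounded $\chi$ vanishing near $r=0$, formula (\ref{Duh}) gives the weakly convergent integral
\begin{equation}\label{Duhp}
\chi(r)(\ba_+-\ba)\psi=i\int_0^\infty e^{iu\tH}\chi(r)G\psi_u\,du .
\end{equation}
For $\psi\in\cH_E$ we have $M\ba_+\psi=\ba_+\psi$ by (\ref{aplus}).

For $\ka>0$ let $\fh_\ka=1(r>\ka)\fh$, and let $\cF_\ka$ be the Fock space over $\fh_\ka$. Recall that a regular representation of the Weyl relations is a multiple of the Fock representation if its number form $\sum_i\|a(h_i)\psi\|^2$ is densely defined, with a bound uniform over orthonormal systems $(h_i)$; see \cite{Ch} and \cite[Section 4]{DG2}. By (\ref{aplus}) this applies to $W_+$ on $\fh_\ka$. We obtain a unitary map
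$$
U_\ka:\cH\to\cV_\ka\otimes\cF_\ka,\qquad U_\ka W_+(h)\phi=\phi\otimes W(h)\Omega\quad(\phi\in\cV_\ka,\ h\in\fh_\ka),
$$
where $\cV_\ka\subset\cH$ is the common kernel of the $a_+(h)$, $h\in\fh_\ka$. By Lemma \ref{Wplus}, $\cV_\ka$ reduces $X$, and $U_\ka XU_\ka^*=X\otimes1+1\otimes X_f$.

Put $X_\ph^\ka=(H_\ph^\ka,P_\ph^\ka)=U_\ka^*(1\otimes X_f)U_\ka$. These operators commute with each other and with $X$. For $\ka'<\ka$,
$$
|P_\ph^{\ka'}-P_\ph^\ka|\le H_\ph^{\ka'}-H_\ph^\ka,\qquad H_\ph^{\ka'}\le H .
$$
Therefore they converge pointwise in a joint spectral representation as $\ka\to0$. We define
$$
X_\ph=(H_\ph,P_\ph)=\lim_{\ka\to0}X_\ph^\ka,\qquad X_+=(H_+,P_+)=X-X_\ph .
$$
These are the energy-momentum of the outgoing radiation and the {\it final energy-momentum} of the particle. We have $|P_\ph|\le H_\ph$ and
\begin{equation}\label{UX}
U_\ka X_+U_\ka^*=X_+\otimes1,\qquad U_\ka X_\ph U_\ka^*=X_\ph\otimes1+1\otimes X_f,\qquad 1(H_\ph<\ka)\cH\subset\cV_\ka .
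\end{equation}

Let $\cV=\bigcap_\ka\cV_\ka=\ker H_\ph$ be the space of asymptotic vacua. The map $\phi\otimes W(h)\Omega\mapsto W_+(h)\phi$ extends to an isometry $\cV\otimes\cF\to\cH$. We denote by $\cK$ the orthogonal complement of its range. It consists of the states which emit infinitely many photons. The space $\cK$ reduces $X$ and all $W_+(h)$, so $U_\ka\cK=(\cK\cap\cV_\ka)\otimes\cF_\ka$. Hence it also reduces $X_\ph$ and $X_+$, and
\begin{equation}\label{Kpos}
1(H_\ph=0)\,\cK=\{0\}.
\end{equation}
Part i) of Theorem \ref{main} amounts to the two statements $\cK=\{0\}$ and $\cV=\cH_1$. One inclusion is easy.

\begin{lemma}\label{H1V}
$\cH_1\subset\cV$.
\end{lemma}
\pru Let $\psi\in1_{\cS_n}(X)\cH$, so that $\psi_\tau=e^{-i\tau\lambda_n(P)}\psi$. In the moving frame consider $\Pi=\Gamma(Q)1(N\le j)$, where $Q$ is a finite rank projection in $\fh$. The norm $\|(1-\Pi)\psi_\tau\|$ does not depend on $\tau$ and can be made arbitrarily small. For $h\in\fh_0$,
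$$
\|a(h_\tau)\Pi\|\le\sqrt j\,\sup_q\|Qe^{ik\cdot q}h_\tau\|\to0,\qquad\tau\to\infty,
$$
by the uniform decay of free waves. Since $a^*(h_\tau)\phi_\tau$ is bounded for $\phi\in\Dom(H^{1/2})$, it follows that $\langle\phi,a_+(h)\psi\rangle=0$. \epr

\section{Removal of the Outgoing Photons}

Fix $E$. We introduce a large parameter $t$ and the scales
\begin{equation}\label{scales}
\ka=t^{-2/5},\quad L=t^{1/2},\qquad\mbox{so that}\qquad \ka L=t^{1/10},\quad \frac L{\ka t}=t^{-1/10},\quad t\ka^3=t^{-1/5}.
\end{equation}
A quantity is called {\it negligible} if it is $O(t^{-m})$ for every $m$.

Choose smooth functions with values in $[0,1]$ as follows. The function $\zeta$ vanishes on $(-\infty,7]$ and equals $1$ on $[8,\infty)$. Further, $\chi(r)=\chi_0(r/\ka)\chi_1(r)$ is supported in $(\ka,E+4)$ and equals $1$ on $[2\ka,E+3]$, with $\chi_0,\chi_1$ independent of $t$. For $y\in\R^3$ put
$$
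b_y=\chi(r)\,\zeta\Big(\frac{s-\om\cdot y}L\Big)\,\chi(r),\qquad C_y=\cos\frac{\pi b_y}2,\qquad S_y=\sin\frac{\pi b_y}2 .
$$
The operator $0\le b_y\le1$ selects the photons which are moving away from $y$ at a distance of order at least $L$.

On $\cH\otimes\cF_\ka$ we define the unitary operator
$$
R_y=\Gamma\begin{pmatrix}C_y&-S_y\\ S_y&C_y\end{pmatrix},
$$
where $\cF\otimes\cF_\ka$ is identified with the Fock space over $\fh\oplus\fh_\ka$. It moves the selected photons into the auxiliary space $\cF_\ka$, and it commutes with $q$. We also define $R_y^+$ on
$$
\cH\otimes\cF_\ka\cong\cV_\ka\otimes\cF_\ka\otimes\cF_\ka
$$
by applying the same second quantized rotation to the last two factors. Thus $R_y^+$ removes asymptotic photons. It commutes with $X_+$ and preserves $\cK\otimes\cF_\ka$.

Below, $R_y\psi$ and $R_y^+\psi$ stand for the images of $\psi\otimes\Omega$. Operators defined on $\cH$ act on the first factor of $\cH\otimes\cF_\ka$. If we project $R_y^+\psi$ onto $\cV_\ka\otimes\cF_\ka$, only the term in which every photon has been moved survives:
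\begin{equation}\label{exact}
1(H_\ph^\ka=0)\,R_y^+\psi=(1\otimes\Gamma(S_y))\,U_\ka\psi .
\end{equation}

For $y\in L\mathbb Z^3$ let $1_y$ and $\tilde1_y$ be the indicator functions, in $q$, of the cubes with centre $y$ and sides $L$ and $3L$. Then
$$
R=\sum_y1_yR_y
$$
is an isometry from $\cH$ to $\cH\otimes\cF_\ka$. The next two propositions are proved in Sections 9 and 10.

\begin{pro}\label{compare}
The following holds uniformly in $y$ and in unit vectors $\psi\in\cH_E$.

\noindent i) $\|\tilde1_y(R_y-R_y^+)\psi\|$ is negligible.

\noindent ii) If $\ve>0$ is fixed and $\psi=1(H_\ph\le\ve)\psi$, then $\|1(H_\ph>2\ve)R_y^+\psi\|$ is negligible.
\end{pro}

\begin{pro}\label{cloud}
For every $E$ there is a finite rank projection $\Pi$ in $\cF$, acting in the moving frame, such that
\begin{equation}\label{lower}
\liminf_{t\to\infty}\frac1t\int_t^{2t}\|\Pi R\psi_\tau\|^2d\tau\ge\frac14\|\psi\|^2\qquad\mbox{for all }\psi\in\cH_E .
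\end{equation}
\end{pro}

Note that $\Pi$ commutes with both $P$ and $q$. For fixed $\psi\in\cH_E$ and $\tau\le2t$, the cubes with $|y|>3t$ carry a vanishing part of $\psi_\tau$ by (\ref{ball}). The number of remaining cubes is a power of $t$. So Proposition \ref{compare} implies
\begin{equation}\label{RR}
\sup_{t\le\tau\le2t}\Big\|R\psi_\tau-\sum_{|y|\le3t}1_yR_y^+\psi_\tau\Big\|\to0,\qquad t\to\infty .
\end{equation}

\section{Spectral Concentration in Spacelike Directions}

Let $\Pi$ be a finite rank projection in $\cF$, and fix $c\in(c_E,1)$. For $x=(\lambda,\xi)\in\R^4$ and $\delta>0$ define
$$
\eta(x,\delta)=\sup_{|P-\xi|<\delta}\big\|1\big(c|P-\xi|<H(P)-\lambda<\delta\big)\,\Pi\big\| .
$$

\begin{lemma}\label{cone}
The function $\eta(\cdot,\delta)$ is lower semicontinuous. For every $x$ with $\lambda\le E$ we have $\eta(x,\delta)\to0$ as $\delta\to0$.
\end{lemma}
\pru The spectral measure of an open interval is lower semicontinuous in its endpoints, and suprema preserve this property. This gives the first statement.

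For the second, let $\delta_j\to0$ and $\ve_j=|P_j-\xi|<\delta_j$. It suffices to show that
\begin{equation}\label{cone1}
1\big(c\ve_j<H(P_j)-\lambda<\delta_j\big)\vp\to0\qquad\mbox{for every }\vp\in\cF .
\end{equation}
If $\Lambda_x\vp=0$, then the spectral measures of $H(P_j)$ in the state $\vp$ converge weakly to a measure without an atom at $\lambda$. This gives (\ref{cone1}).

Now let $\Lambda_x\vp=\vp$. We use first order perturbation theory in the spirit of \cite[Chapter VIII]{Ka}; the eigenvalue need not be isolated or of finite multiplicity. Passing to subsequences, we may assume that $\ve_j>0$ and $(P_j-\xi)/\ve_j\to n$. Put
$$
B_j=\frac{H(P_j)-\lambda}{\ve_j},\qquad v=n\cdot\nabla H(\xi),\qquad v_0=\Lambda_xv\Lambda_x .
$$
For nonreal $w$ let $\phi=(v_0-w)^{-1}\vp\in\Lambda_x\cF$. The vector $(1-\Lambda_x)v\phi$ lies in the closure of the range of $H(\xi)-\lambda$. So, given $\ve>0$, there is $\phi'$ with
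$$
\|(H(\xi)-\lambda)\phi'+(1-\Lambda_x)v\phi\|<\ve .
$$
By Proposition \ref{fiber},
$$
(B_j-w)(\phi+\ve_j\phi')\ \to\ (v-w)\phi+(H(\xi)-\lambda)\phi' ,
$$
and this limit is within $\ve$ of $\vp$. As $\ve$ is arbitrary, $(B_j-w)^{-1}\vp\to(v_0-w)^{-1}\vp$. Hence the spectral measures of $B_j$ in the state $\vp$ converge weakly to that of $v_0$. By (\ref{cE}) the latter is supported in $[-c_E,c_E]$. Thus $1(B_j\ge c)\vp\to0$. \epr

\section{Scattering Asymptotics}

\subsection{Finiteness of the Number of Emitted Photons}

\begin{pro}\label{nocascade}
$\cK=\{0\}$.
\end{pro}
\pru {\it Step i) Choice of a state.} Suppose that $\cK\ne\{0\}$. Choose $E$ such that $1(H_+\le E-1)\cK\ne\{0\}$. Take $\Pi$ from Proposition \ref{cloud}, and $c$, $\eta$ as in Section 7.

By Lemma \ref{cone}, the half-space $\lambda\le E-1$ is the union of its closed subsets $\{\eta(x,1/j)\le1/20\}$, $j\ge1$. Each of these is covered by countably many closed balls of radius $1/(10j)$. Hence there are $\delta\le1$, a point $x_0$ and a compact subset $\cC$ of this half-space such that
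$$
|x-x_0|\le\frac\delta{10}\ \mbox{ and }\ \eta(x,\delta)\le\frac1{20}\ \mbox{ for }x\in\cC,\qquad \cK_1:=1_{\cC}(X_+)\cK\ne\{0\}.
$$
By (\ref{UX}), both $U_\ka$ and $R_y^+$ map $\cK_1$ into $\cK_1\otimes\cF_\ka$.

For $\phi\in\cK_1$, the distribution of $H_\ph\otimes1$ in the state $U_\ka\phi$ is that of $H_\ph-H_\ph^\ka$ in the state $\phi$. It concentrates at zero as $\ka\to0$. We can therefore fix a vector
$$
\psi\in1(H_\ph\le\ve)\cK_1,\qquad\|\psi\|=1,\qquad\mbox{where }\ve=\delta/100 .
$$
Note that $\psi\in\cH_E$, and that every $\psi_\tau$ has the same properties. We shall show that $\psi$ violates (\ref{lower}).

\medskip
\noindent{\it Step ii) A separating surface.} Define the $c$-Lipschitz function
$$
\ell(P)=\min_{(\lambda,\xi)\in\cC}\big(\lambda+c|P-\xi|\big).
$$
In the fiber over $P$, apply the bound on $\eta$ at a point where this minimum is attained. This gives
\begin{equation}\label{above}
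\big\|\Pi\;1(|X-x_0|<\delta/2)\;1(H>\ell(P))\big\|\le\frac1{20}.
\end{equation}
On the other hand, on $\cK_1$ we have $\ell(P)\le H_++c|P_\ph|$, since $X_+\in\cC$. Thus
\begin{equation}\label{causal}
H-\ell(P)\ge(1-c)H_\ph>0,\qquad |X-x_0|\le\frac\delta{10}+2H_\ph\qquad\mbox{on }\cK_1 .
\end{equation}
These inequalities hold almost everywhere for the joint spectral measure. The strict one is (\ref{Kpos}).

Put $\nu=(1-c)\ka/4$. By mollification we find $\tilde\ell$ with $\ell\le\tilde\ell\le\ell+2\nu$ and $|\partial^\alpha\tilde\ell|\le C_\alpha\nu^{1-|\alpha|}$ for $|\alpha|\ge1$. Let $0\le f\le1$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$
F=f\Big(\frac{H-\tilde\ell(P)}\nu\Big).
$$
Since $f'\in C_0^\infty(\R)$, the Fourier representation of $f$ and Proposition \ref{fiber} give
\begin{equation}\label{dF}
\|\partial^\alpha_PF(P)\|\le C_\alpha\ka^{-|\alpha|}.
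\end{equation}
We write $\Phi_y=R_y^+\psi_\tau$ and split $\Phi_y=(1-F)\Phi_y+F\Phi_y$.

\medskip
\noindent{\it Step iii) The part close to the surface.} On the range of $1-F$ we have $H-\ell(P)\le3\nu$. On $\cK_1$ this forces $H_\ph<\ka$, by (\ref{causal}). Hence (\ref{UX}) and (\ref{exact}) imply
$$
(1-F)\Phi_y=(1\otimes\Gamma(S_y))\,(1-F)\,U_\ka\psi_\tau .
$$
Here $y$ enters only through a contraction on the auxiliary space. Therefore
\begin{equation}\label{part1}
\sum_y\|1_y\Pi(1-F)\Phi_y\|^2\le\sum_y\|1_y\Pi(1-F)U_\ka\psi_\tau\|^2=\|\Pi(1-F)U_\ka\psi_\tau\|^2\le\frac1{400}.
\end{equation}
The last inequality follows from (\ref{above}) and (\ref{causal}), because the first factor of $U_\ka\psi_\tau$ lies in $1(H_\ph\le\ve)\cK_1$.

\medskip
\noindent{\it Step iv) The part away from the surface.} Let $0\le\theta\le1$ be a product of smooth functions of $H$ and of $P$, equal to $1$ for $|X-x_0|\le\delta/5$ and supported in $|X-x_0|<\delta/2$. By Proposition \ref{compare} ii) and (\ref{causal}), $(1-\theta)\Phi_y$ is negligible. By (\ref{above}), $\|\Pi F\theta\|\le1/20$.

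Next apply (\ref{pl}) with $Y=\pm q_j$, $j=1,2,3$, and use (\ref{dF}). We obtain
$$
\|1_y\Pi F\theta\,(1-\tilde1_y)\|\le C_m(\ka L)^{-m},
$$
which is negligible. Finally, by Proposition \ref{compare} i), $\|\tilde1_y\Phi_y\|$ differs negligibly from $\|\tilde1_yR_y\psi_\tau\|=\|\tilde1_y\psi_\tau\|$. Since $\sum_y\tilde1_y=27$, we conclude that
\begin{equation}\label{part2}
\sum_{|y|\le3t}\|1_y\Pi F\Phi_y\|^2\le\frac{27}{400}+o(1).
\end{equation}
By (\ref{RR}), (\ref{part1}) and (\ref{part2}),
$$
\limsup_{t\to\infty}\sup_{t\le\tau\le2t}\|\Pi R\psi_\tau\|\le\frac{1+\sqrt{27}}{20}<\frac12 .
$$
This contradicts (\ref{lower}). \epr

\subsection{Proof of Theorem \ref{main}}

{\bf Asymptotics for the field.} It remains to show that $\cV\subset\cH_1$. For $\psi\in\cV$ we have $R_y^+\psi_\tau=\psi_\tau\otimes\Omega$. So (\ref{RR}) and (\ref{lower}) give
\begin{equation}\label{vac}
\liminf_{t\to\infty}\frac1t\int_t^{2t}\|\Pi\psi_\tau\|^2d\tau\ge\frac14\|\psi\|^2,\qquad\psi\in\cV\cap\cH_E .
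\end{equation}
If also $\psi\perp\cH_1$, then $\psi(P)$ lies in the continuous subspace of $H(P)$ for almost every $P$. By Wiener's theorem in each fiber and dominated convergence, the left side of (\ref{vac}) is zero. Thus $\psi=0$. Since $\cV$ and $\cH_1$ reduce $H$ and $E$ is arbitrary, Lemma \ref{H1V} gives $\cV=\cH_1$. Together with Proposition \ref{nocascade} and Lemma \ref{Wplus}, this proves i).

\medskip
\noindent{\bf Asymptotics for the particle.} Let $\phi\in1_{\cS_n}(X)\cH$ and $\xi\in\R^3$. In the moving frame,
$$
(e^{i\xi\cdot q/t}\phi_t)(P)=e^{-it\lambda_n(P-\xi/t)}\phi(P-\xi/t).
$$
By Rademacher's theorem and the continuity of translations in $L^2$, this equals $(e^{i\xi\cdot V}\phi)_t+o(1)$ in norm. Since $q$ commutes with $W(h_t)$,
$$
e^{itH}e^{i\xi\cdot q/t}e^{-itH}\,W_+(h)\phi\ \to\ W_+(h)e^{i\xi\cdot V}\phi .
$$
By i), the unitary groups converge strongly on all of $\cH$, and ii) follows.

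\medskip
\noindent{\bf Spectrum of the fibers.} Apply the Gram--Schmidt procedure to the vectors $1_{\cS_n}(H(P),P)\vp_i$, where $(\vp_i)$ is dense in $\cF$. This gives countably many measurable fields of eigenvectors $\phi_j(P)$, whose nonzero members form an orthonormal basis of the point spectral subspace of $H(P)$.

Apply (\ref{vac}) to the restriction of $\phi_j$ to any bounded set on which its eigenvalue is less than $E$. For this vector $\|\Pi\psi_\tau\|$ is constant. Hence $\|\Pi\phi_j(P)\|^2\ge\frac14\|\phi_j(P)\|^2$ almost everywhere on such sets. By Bessel's inequality there are at most $4\,{\rm rank}\,\Pi$ eigenvalues below $E$.

By i), $\cH_1^\perp$ is a direct sum of subspaces on which $X$ acts as multiplication by
$$
\big(\lambda_n(P-k_1-\dots-k_m)+|k_1|+\dots+|k_m|,\ P\big),\qquad m\ge1 .
$$
The joint spectral measure of $P,k_1,\dots,k_m$ is absolutely continuous. When the other variables are fixed, the first component is a bi-Lipschitz function of $|k_1|$, by Lemma \ref{shells}. So the spectral measure of $X$ on $\cH_1^\perp$ is absolutely continuous on $\R^4$. Disintegration over $P$ completes the proof of iii). \epr

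\begin{remark}\label{other}{\rm
Apart from translation invariance, the proof uses the form of $H$ only through Proposition \ref{fiber}, Lemma \ref{field} and a bound $H_f\le CH$. These hold also for scalar bosons with
$$
H=(1+p^2)^{1/2}+H_f+a(e^{-ik\cdot q}g)+a^*(e^{-ik\cdot q}g)+{\rm const},\qquad g=\hat\rho/\sqrt{2r},
$$
where the constant is large and $G=-e^{-ik\cdot q}g$. Hence Theorem \ref{main} holds for this model under (\ref{rho}). This includes the relativistic model of \cite{FGS}, at every coupling and every energy.}
\end{remark}

\section{Comparison of the Two Removals}

Here we prove Proposition \ref{compare}. By translation invariance we may take $y=0$. We write $b=b_0$ and $I=1(|q|<3L)\ge\tilde1_0$.

\medskip
\noindent{\it Step i) Change of energy.} The operators $R_0$ and $R_0^+$ are the values at $\gamma=\pi/2$ of the unitary groups $e^{\gamma\cL}$ and $e^{\gamma\cL_+}$, where
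$$
\cL=\mathbf c^*b\,\ba-\ba^*b\,\mathbf c,\qquad \cL_+=\mathbf c^*b\,\ba_+-\ba_+^*b\,\mathbf c ,
$$
and $\mathbf c$ is the annihilation operator of the auxiliary space. Put $\Phi(\gamma)=e^{\gamma\cL_+}(\psi\otimes\Omega)$.

In the representation $\cV_\ka\otimes\cF_\ka\otimes\cF_\ka$, the last two factors of $\Phi(\gamma)$ contain at most $E/\ka$ photons, each of energy at most $E+4$. On the subspace where this holds and the first factor has energy at most $E$, the operators $H$, $\mathbf c$, $\cL$ and $\cL_+$ are bounded by powers of $t$.

Let $Y$ be $H\otimes1+1\otimes H_f$ or $H_\ph\otimes1+1\otimes H_f$. Conjugating $e^{\gamma\cL_+}$ by $e^{iuY}$ replaces $b$ by $e^{iur}be^{-iur}$. The $m$-th derivative of the latter in $u$ is $O(L^{-m})$. By the Leibniz rule, the $m$-th derivative of the second quantized rotation, on at most $E/\ka$ photons, is $O((\ka L)^{-m})$. Now (\ref{pl}) proves ii). It also shows that
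\begin{equation}\label{leak}
1(H\ge E+1)\Phi(\gamma)\ \mbox{ is negligible, uniformly in }0\le\gamma\le\pi/2 .
\end{equation}

\medskip
\noindent{\it Step ii) Annihilation of a distant photon.} Let $K=1(H<E+1)$. We use (\ref{M}) with $E+1$ in place of $E$. Together with (\ref{Duhp}) it gives
$$
\chi(\ba_+-\ba)K=-\chi Z_0K+i\int_0^\infty e^{iu\tH}M\chi G\,e^{-iuH}K\,du .
$$
Multiply from the left by $1(z>L)$. The first term is negligible by Lemma \ref{vertex} iii). In the integral, split $\vt_1(r)\chi G$ at $z=L/2+\beta u$. The part with smaller $z$ contributes $O(\langle L+u\rangle^{-m})$ by (\ref{zprop}). The other part contributes $O(\ka^{-1}(\ka(L+u))^{-m})$ by Lemma \ref{vertex} iii). Both bounds have negligible integrals. Since $I\zeta(s/L)$ is supported in $z>L$, we obtain that
\begin{equation}\label{ann}
\|I\,b\,(\ba_+-\ba)K\|\ \mbox{ is negligible.}
\end{equation}

\medskip
\noindent{\it Step iii) Creation of a distant photon.} Take $\vt\in C_0^\infty(\R)$ equal to $1$ on $[0,2E+5]$, so that $K\chi=K\chi\vt(\tH)$. By (\ref{Zt}), (\ref{aplus}) and (\ref{Duhp}),
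$$
K\chi(\ba_+-\ba)=K\chi Z_\vt+iK\int_0^\infty e^{iu\tH}\chi G\,e^{-iuH}\vt(H)\,du .
$$
Multiply from the left by $1(s>7L)$ and from the right by $I$. The first term is negligible by Lemma \ref{vertex} iii). In the integral we use
$$
1(s>7L)\,e^{iu\tH}=e^{iu\tH}\,1(s>7L+u).
$$
By (\ref{ball}) we may insert $1(|q|<6L+(1-\beta)u)$ to the right of $G$, with an error $O(\langle L+u\rangle^{-m})$. Then Lemma \ref{vertex} iii) applies with $d=L+\beta u$. Hence $Kb(\ba_+-\ba)I$ is negligible. Taking adjoints, we see that
\begin{equation}\label{cre}
\|I\,(\ba_+^*-\ba^*)\,b\,K\|\ \mbox{ is negligible.}
\end{equation}

\medskip
\noindent{\it Step iv)} The operators $\mathbf c$ and $\mathbf c^*$ commute with $I$ and $K$. So (\ref{leak})--(\ref{cre}) imply that $I(\cL_+-\cL)\Phi(\gamma)$ is negligible. Since $I$ commutes with $\cL$,
$$
I(R_0^+-R_0)\psi=\int_0^{\pi/2}e^{(\pi/2-\gamma)\cL}\,I(\cL_+-\cL)\Phi(\gamma)\,d\gamma .
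$$
This proves i). \epr

\section{Compactness of the Photon Cloud}

Here we prove Proposition \ref{cloud}. By (\ref{Zt}), $\cH_E\cap\Dom(N^{1/2})$ is dense in $\cH_E$. Since $R$ is an isometry, it suffices to consider unit vectors $\psi$ from this set, provided that $\Pi$ does not depend on $\psi$. For functions of $\tau$ with values in $\hat\fh\otimes\cH$ we write $\Psi_\tau\simeq\Psi'_\tau$ if
$$
\frac1t\int_t^{2t}\|\Psi_\tau-\Psi'_\tau\|^2d\tau\to0,\qquad t\to\infty .
$$

\noindent{\it Step i) The cloud.} Let $f\in C_0^\infty(\R)$, $0<\sigma\le1$ and $u\ge0$. Split $f(r/\sigma)G$ at $\pm z=\beta u$, and use (\ref{zprop}) and Lemma \ref{vertex} ii). This gives
\begin{equation}\label{wrong}
\|1(\pm z>0)\,e^{\pm iu\tH}\vt_1(H)f(r/\sigma)G\|\le C\min(\sigma,1/u)^2 .
\end{equation}
Hence the operators
$$
Z_\pm=\mp i\int_0^\infty1(\pm z>0)\,e^{\pm iu\tH}MG\,e^{\mp iuH}du
$$
are norm limits of their truncated integrals. Each truncated integral is a vertex multiplied by $1(\pm z>0)$. By Lemma \ref{vertex} i), the operator
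$$
Z=Z_0+Z_++Z_-
$$
is photon-compact. It depends on $E$, but not on $t$ or $\psi$.

\medskip
\noindent{\it Step ii) Incoming photons.} Apply $1(z<0)M$ to (\ref{Duh}). By (\ref{zprop}), the first term has norm at most $C\|1(z<-\beta\tau)\vt_1(r)\ba\psi\|+o(1)$, which tends to zero. Thus
\begin{equation}\label{in}
1(z<0)M\ba\psi_\tau\simeq Z_-\psi_\tau .
\end{equation}

\medskip
\noindent{\it Step iii) Soft photons.} Let $f_\ka=f(r/\ka)$, where $f\in C_0^\infty(-4,4)$ equals $1$ on $[0,3]$. The dual form of (\ref{Kato}) reads
$$
\Big\|\int e^{-iu\tH}\vt_1(H)\,1(|z|<d)\Psi(u)\,du\Big\|^2\le Cd\int\|\Psi(u)\|^2du .
$$
Split $f_\ka G$ into the pieces $|z|<1/\ka$ and $2^j/\ka\le|z|<2^{j+1}/\ka$, $j\ge0$. By (\ref{Duh}), Lemma \ref{vertex} ii) and (\ref{scales}), for $\tau\le2t$,
\begin{equation}\label{soft}
\|f_\ka M\ba\psi_\tau\|\le C\|f_\ka\ba\psi\|+C\sum_{j\ge0}\Big(\frac{2^jt}\ka\Big)^{1/2}(2^{-j}\ka)^2\le o(1)+C(t\ka^3)^{1/2}\to0 .
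\end{equation}

\medskip
\noindent{\it Step iv) Outgoing photons.} Put $\Psi=(1-f_\ka)\ba_+\psi$. By (\ref{aplus}), $\Psi=M\Psi$ is supported in $3\ka\le r\le E$, and $\|\Psi\|^2\le C/\ka$. Apply $1(z>0)M$ to (\ref{Duhp}), with the cutoff $1-f_\ka$ and the vector $\psi_\tau$. By (\ref{wrong}) with $\sigma=\ka$, omitting this cutoff from the integral changes it by $O(\ka)$. Therefore
\begin{equation}\label{out}
1(z>0)(1-f_\ka)M\ba\psi_\tau\simeq Z_+\psi_\tau+1(z>0)e^{-i\tau\tH}\Psi .
\end{equation}
By (\ref{Kato}) and (\ref{scales}),
$$
\frac1t\int_t^{2t}\|1(|z|<11L)e^{-i\tau\tH}\Psi\|^2d\tau\le\frac{CL}{\ka t}\to0 .
$$
So in the last term of (\ref{out}) we may replace $1(z>0)$ by $\zeta_1=\zeta(z/L-3)$. Combining (\ref{M}) with (\ref{in})--(\ref{out}), we arrive at
\begin{equation}\label{dec}
\ba\psi_\tau\simeq Z\psi_\tau+\zeta_1e^{-i\tau\tH}\Psi .
\end{equation}

\medskip
\noindent{\it Step v) The effect of the removal.} Let $\mathbf C=\sum_y1_yC_y$, a contraction on $\hat\fh\otimes\cH$. By the definition of $R$,
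\begin{equation}\label{aR}
\ba R\psi_\tau=(1\otimes R)\,\mathbf C\,\ba\psi_\tau .
\end{equation}
The functional calculus gives $\|C_yh\|\le\frac\pi2\|(1-b_y)h\|$ and $\|(1-C_y)h\|\le\frac\pi2\|b_yh\|$.

On the support of $1_y\zeta_1$ we have $s-\om\cdot y\ge9L$, so the middle factor of $b_y$ equals one there. Moreover, $\|(1-\chi)\zeta_11(3\ka\le r\le E)\|=O((\ka L)^{-m})$ by (\ref{pl}) with $Y=\pm r$. Hence $\mathbf C\zeta_1e^{-i\tau\tH}\Psi$ is negligible.

On the other hand, $e^{ik\cdot q}b_ye^{-ik\cdot q}=b_{y-q}$, and for every fixed $h\in\hat\fh$,
$$
\sup_{|y-q|\le L}\|b_{y-q}h\|\le\|1(s>6L)\chi h\|\to0 ,
$$
because $\chi h$ converges as $t\to\infty$. As $Z$ is photon-compact, $\|(\mathbf C-1)Z\|\to0$. Now (\ref{dec}) yields
\begin{equation}\label{CZ}
\mathbf C\,\ba\psi_\tau\simeq Z\psi_\tau .
\end{equation}

Choose a finite rank projection $Q$ in $\fh$ with $\|(1(r>0)-Q)e^{ik\cdot q}Z\|\le1/4$, and an integer $j>16\|Z\|^2$. The projection $\Pi=\Gamma(Q)1(N\le j)$ has finite rank and satisfies
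$$
1-\Pi\le d\Gamma(1-Q)+N/j .
$$
By (\ref{aR}) and (\ref{CZ}),
$$
\limsup_{t\to\infty}\frac1t\int_t^{2t}\|(1-\Pi)R\psi_\tau\|^2d\tau\le\frac1{16}+\frac1{16}.
$$
This proves (\ref{lower}), and the proof of Theorem \ref{main} is complete. \epr

\appendix

\section{The Kinetic Energy}

The operators $D_j$ extend to symmetric operators on $\Dom(T)$, and for $|n|=1$ we have $\|n\cdot D\psi\|\le\|(T^2-1)^{1/2}\psi\|$. The same holds in each fiber, where $\Dom(T(P))$ does not depend on $P$.

We use two general facts. Let $T_1,T_2$ be strictly positive self-adjoint operators with the same domain. First, if $Y$ is symmetric and $\|Y\psi\|\le c_i\|T_i\psi\|$ for $i=1,2$, then the Heinz--Kato inequality gives
\begin{equation}\label{HKi}
|\langle\phi,Y\psi\rangle|\le\sqrt{c_1c_2}\,\|T_1^{1/2}\phi\|\,\|T_2^{1/2}\psi\| .
\end{equation}
Second, put $\Sigma(Y)=\int_0^\infty e^{-uT_1}Ye^{-uT_2}du$. Differentiating $e^{-uT_1}Ye^{-uT_2}$ in $u$, we obtain, as forms on the common domain,
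\begin{equation}\label{Syl}
\Sigma(T_1Y+YT_2)=Y,\qquad\mbox{and in particular}\qquad T_1-T_2=\Sigma(T_1^2-T_2^2).
\end{equation}

\noindent{\bf Proof of Proposition \ref{fiber}.} Take $T_1=T(P-k)$ and $T_2=T(P)$, and define $J(P,k)=2\Sigma(D(P))$. By (\ref{HKi}) and the identity $2\int_0^\infty\|T_i^{1/2}e^{-uT_i}\psi\|^2du=\|\psi\|^2$, each component of $J$ has norm at most $\langle k\rangle^{1/2}$. By (\ref{Syl}),
\begin{equation}\label{TT}
T(P)-T(P-k)=k\cdot J(P,k)-k^2\Sigma(1).
\end{equation}
Hence $T(P)-T(0)$ is bounded and Lipschitz continuous in $P$.

Subtract the equations $T_1J+JT_2=2D$ at two points $(P,k)$ and $(P',k')$. With primes referring to the second point, we obtain
$$
J'-J=\Sigma'\big(2(P'-P)-(T_1'-T_1)J-J(T_2'-T_2)\big).
$$
So $J$ is continuous, and (\ref{TT}) gives $\nabla T(P)=J(P,0)$. It follows that
$$
\partial J=\Sigma\big(2\partial P-(\partial T_1)J-J\partial T_2\big)
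$$
for any first derivative $\partial$ in $(P,k)$. By induction and the Duhamel formula for $e^{-uT_i}$, the functions $T(P)-T(0)$ and $J$ are smooth, and
\begin{equation}\label{dJ}
\|\partial^\alpha J(P,k)\|\le C_\alpha\langle k\rangle^{1/2}.
\end{equation}

Next, (\ref{HKi}) with $T_1=T_2=(T^2-1+\ve)^{1/2}$ and $\ve\to0$ gives $\pm n\cdot D\le(T^2-1)^{1/2}$. For $k=0$ the map $\Sigma$ preserves positivity, so
$$
\pm n\cdot\nabla T(P)\le(1-T(P)^{-2})^{1/2}.
$$
The function $(1-u^{-2})^{1/2}$ is concave and increasing on $[1,\infty)$. Now (\ref{cE}) follows from Jensen's inequality and $T\le H$. \epr

\noindent{\bf Proof of Lemma \ref{field}.} Define
$$
(G\psi)(k)=e^{-ik\cdot q}\sum_jg_j(k)J_j(P,k)\psi .
$$
By (\ref{rho}), $\hat\rho$ is smooth and $\hat\rho(0)=0$. Thus $rg_j(r\om)$ is $r^{3/2}$ times a smooth function of $(r,\om)$; this is where neutrality enters. Also $\langle k\rangle^{1/2}g_j\in\fh$. By (\ref{dJ}), $G$ is a vertex.

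We have $W(h)^*DW(h)=D-\alpha(q)$, where $\alpha_j(q)=2\,{\rm Re}\langle h,e^{-ik\cdot q}g_j\rangle$. The field $\alpha$ is divergence free and bounded together with its derivatives. So $T_\ve=W(\ve h)^*TW(\ve h)$ has the same domain as $T$. By (\ref{Syl}), for $\psi\in\Dom(T)$,
$$
\frac{T_\ve-T}\ve\,\psi=\int_0^\infty e^{-uT_\ve}(\ve\alpha^2-2\alpha\cdot D)e^{-uT}\psi\,du\ \to\ -2\int_0^\infty e^{-uT}\alpha\cdot D\,e^{-uT}\psi\,du
$$
as $\ve\to0$. Since $Te^{-ik\cdot q}=e^{-ik\cdot q}T(P-k)$, the limit equals $-(G_h+G_h^*)\psi$. The group property of $W(\ve h)$ now gives $W(h)^*TW(h)-T=B(h)$, with $B(h)$ as in (\ref{B}).

Consequently $W(h)$ preserves the form domain of $H$. On that domain $\frac d{d\tau}W(h_\tau)=-i[H_f,W(h_\tau)]$ as forms. This proves (\ref{dW}) between vectors of bounded energy. It then holds strongly, because its right side is bounded and strongly continuous.

Finally, integrate (\ref{dW}), replace $h$ by $\ve h$, differentiate at $\ve=0$, and take the part which is antilinear in $h$. The result is (\ref{Duh}). \epr

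\section{Proof of Lemma \ref{speed}}

We may assume that $a=0$. We treat $\tau\ge0$; for $\tau<0$ one reverses the sign of the absorbing term below.

Choose $0\le\vt_1\le1$ in $C_0^\infty(-\infty,E)$, for a suitable $E$, equal to $1$ on the support of $\vt$. Put
$$
H'=H-i(1-\vt_1(H)),\qquad\mbox{so that}\qquad e^{-i\tau H}\vt(H)=e^{-i\tau H'}\vt(H).
$$
Write $\partial=n\cdot\nabla_P$, and fix $c_E<c_1<c_2<c<1$. By (\ref{cE}), the boundedness of $\partial H$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{vb}
\partial H\le c_1+C\,1(H>E)\le c_1+C(1-\vt_1(H)).
\end{equation}

For a smooth operator function $Y(P)$ set $Y_\mu=\sum_{j\le m}(i\mu\partial)^jY/j!$. Then $(\partial_\mu-i\partial)Y_\mu=O(\mu^m)$. By (\ref{vb}), for $0\le\mu\le\mu_0$ with $\mu_0$ small,
$$
{\rm Im}\,H'_\mu=-(1-\vt_1(H))+\mu\,\partial H+O(\mu^2)\le c_2\mu .
$$
Hence $B_\mu=e^{-i\tau H'_\mu}\vt(H)_\mu$ satisfies, by the Duhamel formula,
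$$
\|B_\mu\|\le Ce^{c_2\mu\tau},\qquad\|(\partial_\mu-i\partial)B_\mu\|\le C\langle\tau\rangle\mu^me^{c_2\mu\tau}.
$$

Let $\phi$ and $\psi$ be unit vectors with compact supports in $n\cdot q>d$ and $n\cdot q<0$ respectively. Put
$$
w(\mu)=\langle e^{-\mu n\cdot q}\phi,\,B_\mu e^{\mu n\cdot q}\psi\rangle .
$$
Since $[n\cdot q,B_\mu]=i\partial B_\mu$, the derivative $w'(\mu)$ is the same matrix element of $(\partial_\mu-i\partial)B_\mu$. Therefore
$$
|w(0)|\le Ce^{-\mu_0(d-c_2\tau)}+C\langle\tau\rangle\int_0^{\mu_0}\mu^me^{-\mu(d-c_2\tau)}d\mu\le C_m\langle d\rangle^{-m}
$$
for $d\ge c\tau$. \epr

\end{document}
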